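# How Many Linear System Solves Does Linear Conic Feasibility Need?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Interior point methods and rescaling algorithms often reach the constraint matrix $A\in\mathbb R^{m\times n}$ only through products with $A$ and $A^\top$ and through linear systems in $AHA^\top$. We determine how many such operations a deterministic algorithm needs, when $H$ may be any positive definite matrix and all other computation is free. Let $m\le n/2$, and suppose that the kernel of $A$ or the image of $A^\top$ contains a positive vector whose average entry is at most $\Gamma\ge2$ times its smallest entry. Deciding which of the two holds takes $\Theta(\min\{m,\sqrt n\log\Gamma\})$ operations. Reducing the duality gap of a linear program by a factor $\varepsilon$, starting on the central path, takes $\Theta(\min\{m,\sqrt n\log\varepsilon^{-1}\})$ operations. Thus the classical $\sqrt n$ bound of path following is optimal, up to a constant factor, among all deterministic algorithms of this kind.

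The same method shows that constant-factor $\ell_p$ regression requires $\Omega\big(n^{|p-2|/(2p+|p-2|)}\big)$ operations, and that $\ell_1$ and $\ell_\infty$ regression require $\Omega(n^{1/3})$. These are the exponents of the best known algorithms.

## 1 Introduction

Let $A$ be a real $m\times n$ matrix of rank $m$. In the terminology of Dadush, Végh and Zambelli [8], the *kernel problem* and the *image problem* for $A$ are the systems

$$Ax=0,\ \ x>0\quad (K_{++}),\qquad\qquad A^\top y>0\quad (I_{++}).$$

At most one of them has a solution. We study the cost of finding out which one, for algorithms that reach $A$ through three kinds of *calls*.

- **(O1)** Given $v\in\mathbb R^n$, return $Av$.
- **(O2)** Given $y\in\mathbb R^m$, return $A^\top y$.
- **(O3)** Given a positive definite $H\in\mathbb R^{n\times n}$ and $r\in\mathbb R^m$, return $(AHA^\top)^{-1}r$.

The results are exact. The matrix $H$ may be dense and arbitrarily ill-conditioned, and the computation between calls is unrestricted. Since $m$ calls reveal $A$, the question is when fewer suffice.

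For a subspace $W\subseteq\mathbb R^n$, with $\vec e$ the all-ones vector, define

$$\Gamma(W)=\inf\{\vec e^{\,\top}x/n:\ x\in W,\ x\ge\vec e\,\},\qquad \Gamma_A=\min\{\Gamma(\ker A),\ \Gamma(\operatorname{im}A^\top)\}.$$

So $\Gamma_A$ is the smallest ratio between the average and the minimum entry of a positive vector in either subspace. If $\Gamma_A\le\Gamma$, then path following solves the feasible system with $O(\sqrt n\log\Gamma)$ calls. The factor $\sqrt n$ goes back to Renegar [24], and for $m=\Theta(n)$ it has not been improved since. We prove that no deterministic algorithm in this model can improve it.

**Previous work.** Short-step interior point methods reduce the duality gap by a factor $\varepsilon$ with $O(\sqrt n\log\varepsilon^{-1})$ linear system solves [13, 18, 24]. Lee and Sidford [15] replaced $\sqrt n$ by $\sqrt m$ times polylogarithmic factors, using random projections to estimate leverage scores. Mądry [16] went below $\sqrt n$ for unit-capacity flows. Rescaling algorithms [7, 8, 23] offer a different route to polynomial time, and it is natural to ask whether some better rescaling could overtake path following. The recent strongly polynomial algorithm [22] concerns arithmetic operations on an explicitly given matrix, which is a different measure.

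For constant-factor $\ell_\infty$ and $\ell_1$ regression, $\tilde O(n^{1/3})$ solves suffice [5, 6, 11]. Adil, Kyng, Peng and Sachdeva [1] solve $\ell_p$ regression with $\tilde O_p(n^{|p-2|/(2p+|p-2|)})$ solves.

The known lower bounds for interior point methods restrict how the iterates move. Todd and Ye [25] showed that a family of long-step methods needs $\Omega(n^{1/3})$ iterations to reduce the gap by a constant factor. Deza, Nematollahi and Terlaky [9] came within polylogarithmic factors of $\sqrt n$ for methods that stay near the central path. Nesterov and Todd [21] treated short-step methods by Riemannian geometry. The exponential bounds of [2, 3] hold for methods confined to a neighbourhood of a central path, on instances with very large coefficients.

Lower bounds that allow arbitrary iterates are known for other oracles. These include first order oracles [20], matrix-vector products [14, 19], ball optimization [4] and membership [26]; see [10] for packing and covering programs. Those arguments do not cover (O3), whose result depends on all of $A$ through an inverse. We are not aware of an earlier polynomial lower bound that allows both (O3) and arbitrary iterates.

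**Our contributions.** For *conic feasibility*, we show that $\Theta(\min\{m,\sqrt n\log\Gamma\})$ calls are necessary and sufficient (Theorems 3.1 and 3.7). When $m\ge\sqrt n$, this gives $\Omega(\sqrt n)$ calls already for $\Gamma=2$. Corollary 3.2 restates the bound in terms of Goffin's measure.

For *linear programming*, we obtain the analogous tight bound in terms of the duality gap, even when a point on the central path is supplied (Theorem 3.8). It applies to every deterministic choice of barrier, weights, step lengths and correctors that can be computed from the calls.

For *regression*, we match the exponents of [1, 5, 6, 11] for every $p\in[1,\infty]$ (Theorem 4.1). Table 1 collects the results.

| Problem | Calls that suffice | Calls needed (this paper) |
|---|---|---|
| Conic feasibility, $\Gamma_A\le\Gamma$ | $O(\min\{m,\sqrt n\log\Gamma\})$ | $\Omega(\min\{m,\sqrt n\log\Gamma\})$ |
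| LP, gap reduced by $\varepsilon$ | $O(\min\{m,\sqrt n\log\varepsilon^{-1}\})$ | $\Omega(\min\{m,\sqrt n\log\varepsilon^{-1}\})$ |
| $\ell_1$ and $\ell_\infty$ regression | $\tilde O(n^{1/3})$ | $\Omega(n^{1/3})$ |
| $\ell_p$ regression, $a=\lvert\frac12-\frac1p\rvert$ | $\tilde O_p(n^{a/(1+a)})$ | $\Omega(n^{a/(1+a)})$ |

*Table 1: Deterministic algorithms, $m\le n/2$. The last two rows are for constant-factor approximation and $m\ge n/4$.*

All our lower bounds are for deterministic algorithms. For general $m$ this restriction is needed. When $n=m^2$ and $\Gamma=2$, we show that $\Omega(m)$ calls are required, while the randomized method of [15] uses $\tilde O(\sqrt m)$.

The proofs use a resisting oracle in the sense of Nemirovski and Yudin [20], with an orthogonal map built during the run as in [19]. The new step is an *elimination*. Every weighted least squares problem can be answered so that the primal and dual parts of the answer each have a large entry. The adversary then removes the coordinates of these entries. What remains is an unconstrained instance on the other coordinates, and the condition measure has grown by a factor of only $1+O(1/\sqrt n)$.

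Section 2 develops the elimination. Section 3 applies it to conic feasibility and linear programming, and Section 4 to regression.

### 1.1 Notation and preliminaries

Vectors and matrices are indexed by finite sets. We write $x_K$ for the restriction of $x$ to $K$, $\vec e_i$ for a unit vector, and $x^+,x^-\ge0$ for the positive and negative parts of $x$. Unmarked norms are Euclidean or spectral. Constants hidden by $O$, $\Omega$ and $\Theta$ are absolute, and we make no attempt to optimize the explicit ones.

**Queries.** A *query* in $\mathbb R^B$ is a pair $(H,b)$ with $H$ positive definite and $b\in\mathbb R^B$. The *answer* of a subspace $W$ is the minimizer of $\frac12x^\top Hx-b^\top x$ over $W$. Equivalently, it is the unique $x\in W$ with $b-Hx\in W^\perp$.

The answer of $\operatorname{im}A^\top$ is $A^\top(AHA^\top)^{-1}Ab$, which costs three calls. The definition also gives the following symmetry:

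$$x\text{ is the answer of }W\text{ to }(H^{-1},H^{-1}b)\iff H^{-1}(b-x)\text{ is the answer of }W^\perp\text{ to }(H,b).\tag{1}$$

**The Goffin measure.** Let $\hat a_j$ be the normalized columns of $A$, with $\hat0=0$. Goffin's measure [12] is $\rho_A=\max_{\|y\|=1}\min_j\hat a_j^\top y$. The next lemma is proved in Appendix A.

**Lemma 1.1.** *Let $A$ have orthonormal rows. If $\Gamma(\operatorname{im}A^\top)\le\Gamma$, then $\rho_A\ge1/(n\Gamma)$. If $\Gamma(\ker A)\le\Gamma$, then $\rho_A\le-1/(2n\Gamma)$.*

### 1.2 Algorithms in the model

**Interior point methods.** For a subspace $W\subseteq\mathbb R^n$, consider the dual pair of programs

$$\min\{\vec e^{\,\top}z:\ z\in\vec e+W,\ z\ge0\},\qquad \min\{\vec e^{\,\top}s:\ s\in\vec e+W^\perp,\ s\ge0\}.\tag{2}$$

Every linear program with a known point on its central path takes this form after scaling. A feasible pair has duality gap $z^\top s=\vec e^{\,\top}z+\vec e^{\,\top}s-n$, so the two optimal values add up to $n$.

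A Newton step solves $S\Delta z+Z\Delta s=r$ with $\Delta z\in W$ and $\Delta s\in W^\perp$, where $Z=\operatorname{diag}(z)$ and $S=\operatorname{diag}(s)$. This is the query $(Z^{-1}S,Z^{-1}r)$. Started at $z=s=\vec e$, the short-step method keeps both iterates feasible and multiplies the gap by $1-0.4/\sqrt n$ with each Newton step [13, 18]; see [27, Chapter 5].

**Rescaling algorithms.** A first order step of the projection and rescaling methods [7, 23] projects one vector onto a diagonally rescaled subspace, which is one query. In the oracle version of the image algorithm of [8], a separation step costs one call (O2) and one call (O1). Its rescalings act on $\mathbb R^m$ and are free.

An implementation that forms a whole projection matrix has in effect read $A$. Our bounds say nothing about its running time.

## 2 Settling queries

### 2.1 Frames

The adversary records its commitments in a *frame*. A frame in $\mathbb R^I$ with *free set* $B$ is a pair $F=(U,P)$. Here $U\subseteq\mathbb R^I$ is a subspace, $P:\mathbb R^B\to\mathbb R^I$ is linear, and the map $(u,x')\mapsto u+Px'$ is injective on $U\times\mathbb R^B$. The *lift* of a subspace $W'\subseteq\mathbb R^B$ is

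$$F(W')=U+PW'.$$

It has dimension $\dim U+\dim W'$. Let $V=(U+\operatorname{im}P)^\perp$. The lifts are exactly the subspaces $W$ with $U\subseteq W$ and $V\subseteq W^\perp$.

If $F'=(U',P')$ is a frame in $\mathbb R^B$, then $F\circ F'=(U+PU',PP')$ is a frame whose lifts are the subspaces $F(F'(W''))$. The dimensions of $U$ and of $V$ add under composition.

We say that $F$ *settles* $(H,b)$ if some $x\in U$ satisfies $b-Hx\in V$. Equivalently, the answer of the largest lift $V^\perp$ lies in $U$. In that case $x$ is the answer of every lift.

**Lemma 2.1.** *For every frame $F=(U,P)$ and query $(H,b)$ there is a reduced query $(H',b')$ in $\mathbb R^B$, and an affine map $u:\mathbb R^B\to U$, with the following properties.*

*(i) If $x'$ is the answer of $W'$ to $(H',b')$, then $u(x')+Px'$ is the answer of $F(W')$ to $(H,b)$.*

*(ii) If $F'$ settles $(H',b')$, then $F\circ F'$ settles $(H,b)$.*

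*Proof.* Let $\varphi(x)=\frac12x^\top Hx-b^\top x$, and let $u(x')$ minimize $\varphi(u+Px')$ over $u\in U$. This map is affine, and

$$\varphi(u(x')+Px')=\tfrac12x'^\top H'x'-b'^\top x'+\text{const}.$$

The matrix $H'$ is a Schur complement of a positive definite form on $U\times\mathbb R^B$, so it is positive definite. This proves (i).

For (ii), apply (i) to the largest lift of $F'$. Its answer $x'$ lies in $U'$, so $u(x')+Px'\in U+PU'$. ∎

An *adversary* starts from a fixed frame and plays in rounds. In each round it receives a query and replaces its frame $F$ by some $F\circ F'$. The new frame must settle the query, and both $\dim U$ and $\dim V$ must increase.

By Lemma 2.1, it is enough to specify how $F'$ is chosen for the reduced query. For the same reason, an adversary remains an adversary if its frames are composed on the left with a fixed frame.

The next lemma transfers an adversary to the calls (O1)–(O3). Its proof is in Appendix A.

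**Lemma 2.2.** *Let $2T\le m$. Consider a deterministic algorithm and an adversary in $\mathbb R^n$ that can play $2T$ rounds. There is a run of the adversary with the following property. For every $m$-dimensional lift $W$ of the final frame there is a matrix $A$ with orthonormal rows and $\operatorname{im}A^\top=W$, and the first $T$ calls of the algorithm and their results are the same for all these matrices.*

*The same holds, for a possibly different run, with $(n-m)$-dimensional lifts and $\ker A=W$.*

### 2.2 Eliminations

A pair $(x,s)$ is a possible response to $(H,b)$ if $Hx+s=b$ and $x^\top s=0$. Following Minty [17], we parametrize such pairs by $x-s$. Before that, we scale $H$ so that neither $x$ nor $s$ is favoured.

**Lemma 2.3.** *Let $(H,b)$ be a query in $\mathbb R^B$ and let $\emptyset\ne G\subseteq B$. There are a symmetric matrix $J$ with $0\prec J\prec I$ and a unit vector $c$ with the following properties.*

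*(i) The average of $J_{ii}$ over $i\in G$ is $1/2$. At least $|G|/3$ indices in $G$ have $J_{ii}\ge1/4$, and at least $|G|/3$ have $J_{ii}\le3/4$.*

*(ii) For every unit vector $y$ there is $\lambda\in[0,2]$ such that*

$$x=Jy+\lambda c,\qquad s=x-y$$

*are orthogonal and have norm at most $1$. Every frame with $x\in U$ and $s\in V$ settles $(H,b)$.*

*Proof.* Every frame settles $(H,0)$, so we may assume $b\neq0$.

**(i)** The matrix $(I+H/\theta)^{-1}$ depends continuously on $\theta>0$. It tends to $0$ as $\theta\to0$ and to $I$ as $\theta\to\infty$. Choose $\theta$ so that its diagonal averages $1/2$ on $G$, and call this matrix $J$.

If a fraction $\phi$ of $G$ has $J_{ii}\ge1/4$, then $1/2\le\phi+(1-\phi)/4$, so $\phi\ge1/3$. The other count follows by considering $I-J$.

**(ii)** Let $c=Jb/\|Jb\|$. At $\lambda=0$ we have $x^\top s=-y^\top J(I-J)y<0$, and $x^\top s\to\infty$ as $\lambda\to\infty$. Choose $\lambda>0$ with $x^\top s=0$. Then $\|x\|^2+\|s\|^2=\|y\|^2=1$, and $\lambda\le\|x\|+\|Jy\|\le2$.

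Multiplying the definition of $x$ by $I+H/\theta$ gives $Hx/\theta+s=\lambda'b$, where $\lambda'=\lambda/\|Jb\|>0$. Hence $\tilde x=x/(\theta\lambda')$ lies in $U$, and $b-H\tilde x=s/\lambda'$ lies in $V$. ∎

We now construct frames with $x\in U$ and $s\in V$. Given a partition $B=B'\cup K\cup L$, we write vectors in the block order $(B',K,L)$.

**Lemma 2.4.** *Let $x,s\in\mathbb R^B$ be orthogonal, of norm at most $1$, with $x_L\ne0$ and $s_K\neq0$. Let $M\in\mathbb R^{K\times B'}$ and $N\in\mathbb R^{L\times B'}$ satisfy*

$$x_{B'}=-N^\top x_L,\qquad s_{B'}=-M^\top s_K.\tag{3}$$

*Then there are a matrix $C\in\mathbb R^{K\times L}$ with $\|C\|\le 1/\|x_L\|+(1+\|N\|)/\|s_K\|$ and a frame $E$ with free set $B'$ such that $x\in U$, $s\in V$, $\dim U=|L|$, $\dim V=|K|$, and*

$$E(W')=\{(x'-N^\top z,\ Mx'+Cz,\ z):\ x'\in W',\ z\in\mathbb R^L\},\tag{4}$$

$$E(W')^\perp=\{(s'-M^\top z,\ z,\ N(s'-M^\top z)-C^\top z):\ s'\in W'^\perp,\ z\in\mathbb R^K\}.\tag{5}$$

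*Proof.* For any $C$, formula (4) defines a frame, since $z$ and $x'$ can be recovered from the vector. Expanding the inner product of a vector in (4) with a vector in (5) leaves only $x'^\top s'=0$. The dimensions of the two subspaces add up to $|B|$, so (5) holds. The subspaces $U$ and $V$ are obtained by setting $x'=0$ and $s'=0$, respectively.

Let $g=Ns_{B'}-s_L$. By (3), we have $x\in U$ and $s\in V$ provided that $Cx_L=x_K$ and $C^\top s_K=g$. These two conditions are compatible, because

$$g^\top x_L=-s_{B'}^\top x_{B'}-s_L^\top x_L=s_K^\top x_K.$$

Both are satisfied by

$$C=\frac{x_Kx_L^\top}{\|x_L\|^2}+\frac{s_Kg^\top}{\|s_K\|^2}\Big(I-\frac{x_Lx_L^\top}{\|x_L\|^2}\Big).$$

The norm bound follows from $\|g\|\le1+\|N\|$. ∎

## 3 The Conic Adversary

The adversary must keep open two possibilities: a well-conditioned positive vector in $W$, and one in $W^\perp$. It maintains a positive vector $w$ on the free set, initially $\vec e$, and measures subspaces by

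$$f_w(W)=\inf\{w^\top x:\ x\in W,\ x\ge w\}.$$

Thus $f_{\vec e}(W)=n\Gamma(W)$. The potential is $\|w\|^2$, which bounds $f_w(W)$ whenever $w\in W$.

In each round the adversary gives $x$ two large entries of opposite signs, and does the same for $s$. Opposite signs allow (3) to be solved with *nonnegative* matrices $M$ and $N$ of constant norm. Positive vectors on the remaining coordinates then lift to positive vectors. The four removed coordinates are chosen where $w$ is small, so the potential grows slowly. Algorithm 1 describes one round.

> **Algorithm 1: one round of the Conic Adversary**
>
> **Input:** A query $(H,b)$ in $\mathbb R^B$ and a positive vector $w\in\mathbb R^B$, where $d=|B|\ge10^7$.
>
> **Output:** A frame $F'$ that settles $(H,b)$, and a positive vector $w'$ on its free set.
>
> 1. Let $G=\{i:\ w_i^2\le2\|w\|^2/d\}$, and take $J,c$ from Lemma 2.3.
> 2. Choose disjoint pairs $L=\{l_1,l_2\}$ and $K=\{k_1,k_2\}$ in $G$ such that $J_{ii}\ge1/4$ on $L$, $J_{ii}\le3/4$ on $K$, and $|c_i|\le1/200$ and $|J_{ij}|\le1/100$ for all distinct $i,j\in K\cup L$.
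> 3. Take $x,s$ from Lemma 2.3 for $y=\frac12(\vec e_{l_1}-\vec e_{l_2}-\vec e_{k_1}+\vec e_{k_2})$.
> 4. Let $B'=B\setminus(K\cup L)$ and $h=w_{B'}/\|w_{B'}\|$. Define the rows of $N$ and $M$ by
> $$N_{l_1}=\frac{x_{B'}^-+h}{|x_{l_1}|},\quad N_{l_2}=\frac{x_{B'}^++h}{|x_{l_2}|},\quad M_{k_1}=\frac{s_{B'}^-+h}{|s_{k_1}|},\quad M_{k_2}=\frac{s_{B'}^++h}{|s_{k_2}|}.$$
> 5. **Eliminate:** take $C$ and $E$ from Lemma 2.4.
> 6. **Rescale:** let $p=w_{B'}+N^\top w_L$ and $q=w_{B'}+M^\top w_K$. Set $w'_i=\sqrt{p_iq_i}$ and $D=\operatorname{diag}(\sqrt{p_i/q_i})$.
> 7. Return $F'=E\circ(\{0\},D)$ and $w'$.

**Theorem 3.1.** *Let $n\ge2\cdot10^7$, $1\le m\le n/2$ and $\Gamma\ge1$. Suppose that a deterministic algorithm decides which of $(K_{++})$ and $(I_{++})$ is feasible, for all $A\in\mathbb R^{m\times n}$ with orthonormal rows and $\Gamma_A\le\Gamma$. Then on some such input it makes more than*

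$$\min\Big\{\frac m8,\ \frac{\sqrt n\,\ln\Gamma}{340}\Big\}$$

*calls.*

At least one call is always needed, so the bound $\Omega(\min\{m,\sqrt n\log\Gamma\})$ holds for all $n$. Lemma 1.1 gives the following form.

**Corollary 3.2.** *Let $m\le n/2$ and $0<\rho\le1/(4n)$. Deciding the sign of $\rho_A$ deterministically, under the promise $|\rho_A|\ge\rho$, requires $\Omega\big(\min\{m,\sqrt n\log\frac1{2n\rho}\}\big)$ calls.*

### 3.1 Analysis

We first check that the round can be carried out.

**Lemma 3.3.** *Algorithm 1 is well defined, and $F'$ settles $(H,b)$ with $\dim U=\dim V=2$. Every row of $M$ and $N$ is at least $h$ entrywise. Moreover, $\|M\|,\|N\|\le30$ and $\|C\|\le320$.*

*Proof.* We have $|G|\ge d/2$. By Lemma 2.3(i), each of the four indices in step 2 has at least $d/6$ candidates with the required diagonal entry.

At most $4\cdot10^4$ indices have $|c_i|>1/200$. The rows of $J$ have norm at most $1$, so each chosen index rules out itself and at most $10^4$ others. Since $d/6>7\cdot10^4+3$, the indices can be chosen one at a time.

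By the choice of $y$ and $\lambda\le2$,

$$x_{l_1}\ge\tfrac12J_{l_1l_1}-\tfrac3{200}-\tfrac2{200}\ge\tfrac1{10},\qquad s_{k_1}\ge\tfrac12(1-J_{k_1k_1})-\tfrac3{200}-\tfrac2{200}\ge\tfrac1{10}.$$

In the same way, $x_{l_2}\le-1/10$ and $s_{k_2}\le-1/10$. Hence

$$N^\top x_L=(x_{B'}^-+h)-(x_{B'}^++h)=-x_{B'},$$

and likewise $M^\top s_K=-s_{B'}$. So (3) holds. By Lemmas 2.3 and 2.4, the frame $E$ settles the query. The frame $F'$ has the same $U$ and $V$ as $E$.

The denominators in step 4 lie in $[1/10,1]$, so each row is at least $h$ and has norm at most $20$. This gives $\|M\|,\|N\|\le30$. Lemma 2.4 then gives $\|C\|\le10+310$. Finally, $p$ and $q$ are positive, so step 6 is defined. ∎

The main lemma controls both sides of the alternative with the same vector $w'$.

**Lemma 3.4.** *We have $\|w'\|\le(1+60/\sqrt d)\|w\|$. For every subspace $W''\subseteq\mathbb R^{B'}$, the lift $W=F'(W'')$ satisfies*

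$$f_w(W)\le f_{w'}(W''),\qquad f_w(W^\perp)\le f_{w'}(W''^\perp).$$

*Proof.* Since $K\cup L\subseteq G$, we have $\|w_K\|,\|w_L\|\le2\|w\|/\sqrt d$ and $\|w_{B'}\|\ge\|w\|/2$. Hence $\|p\|,\|q\|\le(1+60/\sqrt d)\|w\|$. The first claim follows from $\|w'\|^2=p^\top q$.

Every entry of $Mw_{B'}$ and of $Nw_{B'}$ is at least $h^\top w_{B'}\ge\|w\|/2$. Every entry of $w_K-Cw_L$ and of $w_L+C^\top w_K$ is at most $642\|w\|/\sqrt d\le\|w\|/2$. Therefore

$$Mw_{B'}+Cw_L\ge w_K,\qquad Nw_{B'}-C^\top w_K\ge w_L.\tag{6}$$

Let $W'=DW''$. Then $W=E(W')$ and $W'^\perp=D^{-1}W''^\perp$. Note that $Dw'=p$ and $D^{-1}w'=q$.

Take $x''\in W''$ with $x''\ge w'$, and put $x'=Dx''$. Then $x'\ge p$ and $q^\top x'=w'^\top x''$. Choosing $z=w_L$ in (4) gives

$$\bar x=(x'-N^\top w_L,\ Mx'+Cw_L,\ w_L)\in W.$$

The first block is at least $w_{B'}$, by the definition of $p$. The second is at least $w_K$, by $M\ge0$, $x'\ge w_{B'}$ and (6). Thus $\bar x\ge w$. By (6) again,

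$$w^\top\bar x=q^\top x'-w_L^\top(Nw_{B'}-C^\top w_K-w_L)\le w'^\top x''.$$

Now take $s''\in W''^\perp$ with $s''\ge w'$, and put $s'=D^{-1}s''$. Then $s'\ge q$ and $p^\top s'=w'^\top s''$. Choosing $z=w_K$ in (5) gives

$$\bar s=(s'-M^\top w_K,\ w_K,\ N(s'-M^\top w_K)-C^\top w_K)\in W^\perp.$$

The first block is at least $w_{B'}$, by the definition of $q$. The third is at least $w_L$, by $N\ge0$ and (6). Thus $\bar s\ge w$. Using $Mp\ge Mw_{B'}$ and (6),

$$w^\top\bar s=p^\top s'-w_K^\top(Mp+Cw_L-w_K)\le w'^\top s''.$$

Taking infima over $x''$ and $s''$ completes the proof. ∎

**Lemma 3.5.** *Let $n\ge2\cdot10^7$, $1\le m\le n/2$ and $t\le m/4$. Start the Conic Adversary with the frame $(\{0\},I_n)$ and $w=\vec e$. It can play $t$ rounds, and its final frame has $m$-dimensional lifts $W_0$ and $W_1$ with*

$$\Gamma(W_0),\ \Gamma(W_1^\perp)\le e^{170t/\sqrt n}.$$

*Proof.* The free set always has at least $n-4t\ge n/2\ge10^7$ elements, so all rounds can be played. By Lemma 3.4, the final vector $w$ satisfies

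$$\|w\|^2\le n\big(1+60\sqrt{2/n}\big)^{2t}\le n\,e^{170t/\sqrt n}.$$

The final frame has $\dim U=2t$, and $1\le m-2t<n-4t$. So on the final free set there are subspaces $W_0'\ni w$ and $W_1'\perp w$, both of dimension $m-2t$. They satisfy $f_w(W_0')\le\|w\|^2$ and $f_w(W_1'^\perp)\le\|w\|^2$.

Let $W_0$ and $W_1$ be their lifts. Applying Lemma 3.4 to each round shows that $n\Gamma(W_0)$ and $n\Gamma(W_1^\perp)$ are at most $\|w\|^2$. ∎

*Proof of Theorem 3.1.* Let $T$ be the integer part of the stated bound, and suppose that the algorithm makes at most $T$ calls on every admissible input. Apply Lemma 2.2 to the Conic Adversary with $t=2T$.

By Lemma 3.5, there are matrices $A_0$ and $A_1$ with orthonormal rows such that $\Gamma(\operatorname{im}A_0^\top)\le\Gamma$ and $\Gamma(\ker A_1)\le\Gamma$, and the algorithm sees the same results on both. It therefore gives the same output. But $(I_{++})$ is feasible for $A_0$ and $(K_{++})$ is feasible for $A_1$, a contradiction. ∎

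### 3.2 Linear programming and the matching upper bound

We embed the conic problem in a program of the form (2), in the spirit of the homogeneous embedding of [28]. Let $F_0=(U_0,P_0)$ be the frame in $\mathbb R^{n+2}$ with

$$U_0=\operatorname{span}\{(2\vec e,1,-n)\},\qquad P_0v=(v,0,-\vec e^{\,\top}v)\quad(v\in\mathbb R^n).$$

For $W\subseteq\mathbb R^n$, the affine space $\vec e+F_0(W)$ consists of the points $z=(x,\alpha,\beta)$ with

$$x-(2\alpha-1)\vec e\in W,\qquad \vec e^{\,\top}x+\beta=1+n\alpha.\tag{7}$$

On this space, $\vec e^{\,\top}z=1+(n+1)\alpha$.

**Lemma 3.6.** *If $\Gamma(W)\le\Gamma$, then (7) has a nonnegative solution with $\alpha=\frac12-\frac1{4\Gamma}$. Every nonnegative solution with $\alpha<\frac12$ yields a positive vector in $W$.*

*Proof.* Take $v\in W$ with $v\ge\vec e$ and $\vec e^{\,\top}v\le n\Gamma$. Put $x=(v-\vec e)/(2\Gamma)$ and $\alpha=\frac12-\frac1{4\Gamma}$. Then $x-(2\alpha-1)\vec e=v/(2\Gamma)\in W$. Also $\vec e^{\,\top}x\le n\alpha$, so $\beta\ge1$.

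For the second claim, the vector $x+(1-2\alpha)\vec e$ is positive and lies in $W$. ∎

**Theorem 3.7.** *For $\Gamma\ge2$, a deterministic algorithm solves $(K_{++})$ or $(I_{++})$ with $O(\min\{m,\sqrt n\log\Gamma\})$ calls whenever $\Gamma_A\le\Gamma$.*

*Proof.* With $m$ calls (O2) we learn $A$, and no further calls are needed.

For the other bound, run the short-step method on (2) for the subspace $F_0(W)$, once with $W=\operatorname{im}A^\top$ and once with $W=\ker A$. By Lemma 2.1(i) and (1), each Newton step costs three calls.

After $O(\sqrt n\log\Gamma)$ steps the gap has dropped from $n+2$ to less than $(n+1)/(4\Gamma)$. In the run with $\Gamma(W)\le\Gamma$, Lemma 3.6 shows that $\alpha<1/2$ at this point, and we obtain a positive $v\in W$. In the image case, $y=(AA^\top)^{-1}Av$ solves $(I_{++})$. ∎

The matrices $H$ in this algorithm are diagonal plus rank at most two. By the Woodbury formula, $O(1)$ calls with diagonal $H$ suffice for each step. So allowing general $H$ in (O3) does not change the complexity.

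**Theorem 3.8.** *Let $1\le m\le n/2$ and $0<\varepsilon\le1/20$. For $A\in\mathbb R^{m\times n}$ of rank $m$, consider the program*

$$\min\{\vec e^{\,\top}x:\ Ax=A\vec e,\ x\ge0\},$$

*for which $(\vec e,\vec e)$ is a central pair with gap $n$. The deterministic call complexity of finding a feasible pair with gap at most $\varepsilon n$ is $\Theta(\min\{m,\sqrt n\log\varepsilon^{-1}\})$. The lower bound holds even for estimating the optimal value to within $\pm\varepsilon n$.*

*Proof.* This is the second program in (2), with $W=\operatorname{im}A^\top$. The upper bound follows by learning $A$ or by running the short-step method.

The optimal value is $n$ if $\vec e\in\operatorname{im}A^\top$ and $0$ if $A\vec e=0$, so at least one call is needed. We may therefore assume $m\ge2$ and $n-2\ge2\cdot10^7$. Let $\Gamma=1/(10\varepsilon)\ge2$, and let $T$ be an integer with

$$T\le\min\{(m-1)/8,\ \sqrt{n-2}\,\ln\Gamma/340\}.$$

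Compose $F_0$ with the Conic Adversary in $\mathbb R^{n-2}$, and play $2T$ rounds as in Lemma 2.2. Lemma 3.5 gives $(m-1)$-dimensional subspaces $W_0,W_1$ with $\Gamma(W_0),\Gamma(W_1^\perp)\le\Gamma$. The algorithm cannot distinguish two matrices with row spaces $F_0(W_0)$ and $F_0(W_1)$ in $T$ calls.

The subspace $W_1$ contains no positive vector. By Lemma 3.6, the optimal values of the first program in (2) for the two matrices differ by at least $(n-1)/(4\Gamma)>2\varepsilon n$. The same is true for the second program, since the two values add up to $n$. No estimate is correct for both matrices. ∎

## 4 The Regression Adversary

We now consider the problem of approximating

$$\operatorname{OPT}_p(A)=\min_y\|A^\top y-\vec e_1\|_p.$$

For $p>2$, the adversary aims for a vector in $W$ that is close to $\vec e_1$ in $\ell_p$. It also aims for a vector in $W^\perp$ that is close to $\vec e_1$ in the dual norm. Large single entries are cheap in the dual norm but expensive in $\ell_p$. We therefore let $L$ be a single coordinate and let $K$ be a block of $r$ coordinates, over which the primal correction is spread evenly.

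Fix the number of rounds $t\ge1$, assume $n\ge10^8t^3$, and set

$$r=\lfloor n/(80t)\rfloor,\qquad \delta=4\sqrt{t/n}.$$

The index $1$ is never eliminated. Round $i$ produces vectors $f_i,g_i$ on the new free set. In later rounds, these are restricted to the current free set.

> **Algorithm 2: round $i$ of the Regression Adversary**
>
> **Input:** A query $(H,b)$ in $\mathbb R^B$, and the vectors $f_j,g_j$ for $j<i$.
>
> **Output:** A frame that settles $(H,b)$.
>
> 1. Let $G=B\setminus\{1\}$ and take $J,c$ from Lemma 2.3. Set $Z=cc^\top+\frac1{100}\sum_{j<i}(f_jf_j^\top+g_jg_j^\top)$.
> 2. Choose $K\subseteq G$ with $|K|=r$, and a vector $\sigma_i$ with entries $\pm r^{-1/2}$ on $K$ and $0$ elsewhere, such that $\sigma_i^\top J\sigma_i\le3/4$ and $\sigma_i^\top Z\sigma_i\le\delta^2$.
> 3. Choose $l_i\in G\setminus K$ with $J_{l_il_i}\ge1/4$, $Z_{l_il_i}\le\delta^2$ and $|(J\sigma_i)_{l_i}|\le1/100$.
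> 4. Take $x,s$ from Lemma 2.3 for $y=(\vec e_{l_i}-\sigma_i)/\sqrt2$.
> 5. Let $L=\{l_i\}$ and $B'=B\setminus(K\cup L)$. Set $f_i=-s_{B'}/(\sigma_i^\top s)$ and $g_i=-x_{B'}/x_{l_i}$.
> 6. **Eliminate:** return the frame of Lemma 2.4 for $M=(\sigma_i)_Kf_i^\top$ and $N=g_i^\top$.

**Theorem 4.1.** *Let $1\le p\le\infty$, $a=|\frac12-\frac1p|$, $\kappa\ge1$ and $1\le m\le n/2$. If $p<2$, assume also that $m\ge n/4$. Every deterministic algorithm that outputs a number in $[\operatorname{OPT}_p(A),\kappa\operatorname{OPT}_p(A)]$, for all $A\in\mathbb R^{m\times n}$ of rank $m$, makes*

$$\Omega\Big(\min\big\{m,\ (n^a/\kappa)^{1/(1+a)}\big\}\Big)$$

*calls on some input.*

The exponent of $n$ is $a/(1+a)=|p-2|/(2p+|p-2|)$, which is $1/3$ for $p=1$ and $p=\infty$. The bound also applies to finding an approximate minimizer $y$, since one more call evaluates it.

### 4.1 Analysis

**Lemma 4.2.** *All $t$ rounds of Algorithm 2 are well defined, and each settles its query. We have $\|f_i\|,\|g_i\|\le10$ for all $i$. For $j<i$, we have $|f_j^\top\sigma_i|\le10\delta$ and $|(g_j)_{l_i}|\le10\delta$.*

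*Proof.* We use induction on $i$. At most $t(r+1)\le n/40$ indices are ever removed, so $|G|\ge n/2$. By the induction hypothesis, $\operatorname{tr}Z\le2t$.

For step 2, choose $K$ and the signs uniformly at random. Then $\mathbb E[\sigma_i\sigma_i^\top]$ is the diagonal matrix with entries $1/|G|$ on $G$ and $0$ elsewhere. Hence

$$\mathbb E[\sigma_i^\top J\sigma_i]=\tfrac12,\qquad \mathbb E[\sigma_i^\top Z\sigma_i]\le\frac{4t}{n}=\frac{\delta^2}4.$$

By Markov's inequality, the two conditions fail with probabilities at most $2/3$ and $1/4$. So a valid choice exists.

For step 3, at least $n/6$ indices in $G$ have $J_{ll}\ge1/4$. At most $2t/\delta^2=n/8$ indices have $Z_{ll}>\delta^2$. At most $10^4$ have $|(J\sigma_i)_l|>1/100$, and at most $n/80$ lie in $K$. These three numbers add up to less than $n/6$, so $l_i$ exists.

The conditions on $Z$ give the claimed bounds for $j<i$. They also give $|c_{l_i}|,|c^\top\sigma_i|\le\delta\le1/100$. Therefore

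$$x_{l_i}=\frac{J_{l_il_i}-(J\sigma_i)_{l_i}}{\sqrt2}+\lambda c_{l_i}\ge\frac1{10},\qquad \sigma_i^\top s=\frac{1-\sigma_i^\top J\sigma_i+(J\sigma_i)_{l_i}}{\sqrt2}+\lambda c^\top\sigma_i\ge\frac1{10}.$$

This shows $\|f_i\|,\|g_i\|\le10$. Condition (3) holds by the definitions in steps 5 and 6, so Lemmas 2.3 and 2.4 apply. ∎

**Lemma 4.3.** *Let $t<k<n-tr$. After $t$ rounds, the frame has $k$-dimensional lifts $W_0$ and $W_1$ such that*

$$\vec e_1+\sum_{j=1}^t\beta_j\sigma_j\in W_0,\qquad \vec e_1+\sum_{j=1}^t\gamma_j\vec e_{l_j}\in W_1^\perp$$

*for some coefficients with $|\beta_j|,|\gamma_j|\le20$.*

*Proof.* The final frame has $\dim U=t$, and its free set has $n-t(r+1)$ elements. On this set, choose subspaces $W_0'\ni\vec e_1$ and $W_1'\perp\vec e_1$ of dimension $k-t$. Let $W_0$ and $W_1$ be their lifts.

Lift $\vec e_1$ through the rounds in reverse order, taking $z=0$ in (4) and (5). In (4), round $j$ extends a vector $x'$ to $x'+(f_j^\top x')\sigma_j$. In (5), it extends $s'$ to $s'+(g_j^\top s')\vec e_{l_j}$. We obtain vectors of the stated form, with

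$$\beta_j=f_j^\top\Big(\vec e_1+\sum_{i>j}\beta_i\sigma_i\Big),\qquad \gamma_j=g_j^\top\Big(\vec e_1+\sum_{i>j}\gamma_i\vec e_{l_i}\Big).$$

Since $\delta t\le1/20$, Lemma 4.2 and downward induction on $j$ give $|\beta_j|\le10+10\delta t\cdot20\le20$. The same calculation bounds $\gamma_j$. ∎

*Proof of Theorem 4.1.* The optimum can be $0$ or $1$, so at least one call is needed. It remains to show that $T\ge1$ calls do not suffice when $t=2T$ satisfies

$$t<m,\qquad t\le10^{-4}(n^a/\kappa)^{1/(1+a)}.$$

These conditions imply $a>0$ and $n\ge10^8t^3$. Conjugate exponents have the same value of $a$. So let $p>2$, let $q$ be its conjugate, and let us treat $\ell_p$ and $\ell_q$ together.

Write the vectors of Lemma 4.3 as $\vec e_1+\xi$ and $\vec e_1+\eta$. Both $\xi$ and $\eta$ vanish at the index $1$. The vectors $\sigma_j$ have disjoint supports, so

$$\|\xi\|_p\le X:=20\,t^{1/p}r^{-a},\qquad \|\eta\|_q\le Y:=20\,t^{1/q}.$$

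Since $r\ge n/(100t)$ and $a\le1/2$,

$$XY=400\,t\,r^{-a}\le4000\,t^{1+a}n^{-a}<\frac1{2\kappa}.\tag{8}$$

Compose the adversary on the left with the diagonal frame that multiplies the first coordinate by a fixed $\tau>0$. The two lifts then satisfy $\vec e_1+\xi/\tau\in W_0$ and $\vec e_1+\tau\eta\in W_1^\perp$. Let $\operatorname{dist}_p$ denote distance in $\ell_p$. Then

$$\operatorname{dist}_p(\vec e_1,W_0)\le X/\tau,\qquad \operatorname{dist}_q(\vec e_1,W_1^\perp)\le\tau Y.$$

For $v\in W_1$ we have $(\vec e_1+\tau\eta)^\top(\vec e_1-v)=1$. For $v\in W_0^\perp$ we have $(\vec e_1+\xi/\tau)^\top(\vec e_1-v)=1$. Hölder's inequality gives

$$\operatorname{dist}_p(\vec e_1,W_1)\ge\frac1{1+\tau Y},\qquad \operatorname{dist}_q(\vec e_1,W_0^\perp)\ge\frac1{1+X/\tau}.$$

For $\ell_p$, take $\tau=1/Y$ and $k=m$, and use Lemma 2.2 with $\operatorname{im}A^\top=W$. For $\ell_q$, take $\tau=X$ and $k=n-m$, and use Lemma 2.2 with $\ker A=W$. In both cases $t<k<n-tr$.

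We obtain two matrices that the algorithm cannot distinguish. One has optimum at most $XY$, and the other has optimum at least $1/2$. By (8), no output is valid for both. ∎

## 5 Conclusions

For deterministic algorithms built from matrix-vector products and weighted least squares solves, we have determined the complexity of linear conic feasibility and linear programming up to constant factors. We have also determined the exponent for constant-factor $\ell_p$ regression. An algorithm that beats $\sqrt n$ must use randomness, information about $A$ beyond these calls, or special structure of the instance.

The main open question concerns randomized algorithms when $m=\Theta(n)$. Our adversary selects the eliminated coordinates after seeing each query, so it does not yield one distribution that is hard for all algorithms. We do not know whether $n^{1/2-c}$ solves can suffice for some $c>0$. The same question arises for deterministic algorithms that are also given leverage scores.

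The hard instances are well conditioned, but they have real entries that depend on the algorithm. It would be useful to have comparable bounds on instances of small encoding length. It also remains to determine the dependence on $\varepsilon$ for $(1+\varepsilon)$-approximate $\ell_\infty$ regression.

## Appendix A Missing proofs

*Proof of Lemma 1.1.* The columns $a_j$ of $A$ have norm at most $1$, and $\|A^\top y\|=\|y\|$ for all $y$.

In the image case, take $y$ with $A^\top y\ge\vec e$ and $\|A^\top y\|_1\le n\Gamma$. Then $\|y\|\le n\Gamma$, and $\hat a_j^\top y\ge1$ for all $j$. Hence $\rho_A\ge1/(n\Gamma)$.

In the kernel case, take $x\in\ker A$ with $x\ge\vec e$ and $\|x\|_1\le n\Gamma$. Let $y$ be a unit vector and let $u=A^\top y$. Since $x^\top u=0$,

$$1\le\sum_jx_j|u_j|=2\sum_jx_ju_j^-\le2n\Gamma\max_ju_j^-.$$

So some $j$ satisfies $\hat a_j^\top y\le a_j^\top y\le-1/(2n\Gamma)$. ∎

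*Proof of Lemma 2.2.* Alongside the frame, we maintain a subspace $Y\subseteq\mathbb R^m$ and a linear isometry $\phi$ from $Y$ into $U$. Initially $Y=\{0\}$. We keep $\dim Y$ at most the number of rounds played, which is at most $\dim U$. We use two procedures, each of which plays one round and increases $\dim Y$ by at most one.

**(a)** Given $y\in\mathbb R^m$, play a round with an arbitrary query. Now $\dim U>\dim Y$, so $\phi$ extends to an isometry from $Y+\mathbb Ry$ into $U$. Output $\phi(y)$.

**(b)** Given $(H,b)$, play a round with this query. All lifts now have the same answer $x\in U$. Since $\dim Y<2T\le m$, we can extend $\phi$ isometrically so that $x$ lies in its image. Output $\phi^{-1}(x)$.

We respond to (O1) by (b) with the query $(I,v)$, and to (O2) by (a). For (O3), we first apply (a) to $r$, obtaining a vector $b$, and then apply (b) to $(H,b)$. The first $T$ calls use at most $2T$ rounds. Any remaining rounds are played with arbitrary queries.

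Let $W$ be an $m$-dimensional lift of the final frame. It is also a lift of every earlier frame. Extend $\phi$ to an isometry from $\mathbb R^m$ onto $W$, and let $A^\top$ be its matrix. Then $AA^\top=I$.

Procedure (a) has output $A^\top y$, and procedure (b) has output $(AHA^\top)^{-1}Ab$. The latter equals $Av$ for the query $(I,v)$, and it equals $(AHA^\top)^{-1}r$ when $b=A^\top r$. So all responses are correct for $A$, and they do not depend on the choice of $W$.

For the second statement, let $\phi$ take values in $V$, whose dimension also increases in every round. In (b), submit the query $(H^{-1},H^{-1}b)$. If $x$ is its settled answer, then $H^{-1}(b-x)\in V$. By (1), this vector is the answer of $W^\perp$ to $(H,b)$ for every lift $W$. The argument above now applies with $W^\perp$ in place of $W$. ∎
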